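\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\operatorname{vr}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{openquestion}{Open question}

\title[Colorings by cells are asymptotically optimal]{Colorings of $\E^n$ by cells are asymptotically optimal, and $\chi(\E^n)\ge 2.468^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Upper bounds on the chromatic number $\chi(\E^n)$ are obtained by cutting the space into cells of diameter at most one and keeping cells of the same color more than one apart. We prove that this method is optimal on the exponential scale: it needs only $e^{o(n)}\chi(\E^n)$ colors. We use this to show that $\chi(\E^n)\ge 2.468^n$ for all large $n$, improving the bound $(2+o(1))^n$. We also show that the base $3\sqrt3/2=2.598\ldots$ of the best upper bound is exact unless kissing numbers exceed the Chabauty--Shannon--Wyner bound by an exponential factor.
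\end{abstract}

\maketitle

\section{Introduction}

The chromatic number $\chi(\E^n)$ is the minimal number of colors in a coloring of $\E^n$ with no monochromatic pair at distance one. Its value is known only for $n=1$. Erd\H os asked whether $\chi(\E^n)^{1/n}$ converges, and to what limit (see \cite{Davies}). A closely related quantity is $m_1(\E^n)$, the supremum of the upper densities of measurable sets with no two points at distance one.

Let us recall the earlier results. Frankl and Wilson \cite{FW} proved that $\chi(\E^n)$ grows exponentially. For a long time the best bounds were $(1.239+o(1))^n$ from below (Raigorodskii \cite{Rai}) and $(3+o(1))^n$ from above (Larman and Rogers \cite{LR}). Both have recently been improved:
\[
(2+o(1))^n\le\chi(\E^n)\le\big(\tfrac{3\sqrt3}{2}+o(1)\big)^n .
\]
The lower bound is due to Davies \cite{Davies} (see also \cite{KKV}), and the upper bound to Hoffman \cite{Hoffman}, with a short proof in \cite{Davies2}. Davies \cite{Davies} conjectured that one of these two bases is the true one. In small dimensions, the best upper bounds come from sublattice colorings of Voronoi cells, see Coulson \cite{Coulson}, Arman, Bondarenko, Prymak and Radchenko \cite{ABPR}, and Ivanov and Glushkova \cite{IG}.

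All these upper bounds rest on one principle: each color class consists of small cells that are far apart. This is much more than the problem requires, since such a class omits a whole range of distances. The authors of \cite{ABPR} ask whether other kinds of colorings can do better. We show that on the exponential scale they cannot.

For $\eta>0$, a \emph{cell coloring of width $1+\eta$} is a coloring in which each color class is a union of sets, called cells, of diameter at most $1$, any two of which are at distance at least $1+\eta$. Cells need not be convex or connected. Let $\chi_c(\E^n,\eta)$ be the least number of colors in a periodic cell coloring of width $1+\eta$ that is constant on the cubes of some grid. Rescaling shows that $\chi(\E^n)\le\chi_c(\E^n,\eta)$.

\begin{theorem}\label{thm:cells}
For every $\eps>0$ there is $\eta>0$ such that
\[
\chi_c(\E^n,\eta)\le e^{\eps n}\chi(\E^n)\qquad\text{for all sufficiently large $n$.}
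\]
\end{theorem}

Behind this is a statement about densities, Proposition~\ref{prop:cells}. It says that sets with \emph{block structure}, in the terminology of Keleti, Matolcsi, de Oliveira Filho and Ruzsa \cite{KMOR}, attain $m_1(\E^n)$ up to a factor $e^{o(n)}$. The coloring problem thus becomes a packing problem, and we obtain two consequences.

\begin{theorem}\label{thm:lower}
For all sufficiently large $n$ we have $m_1(\E^n)\le 2.468^{-n}$ and $\chi(\E^n)\ge 2.468^n$.
\end{theorem}

This excludes the first alternative in Davies's conjecture, and leaves a gap of less than $5.3\%$ between the bases. For large $n$ it also improves Coulson's lower bound $2^{n+1}-1$ for sublattice colorings, as requested in \cite{ABPR}.

Let $\tau_n$ be the kissing number of $\E^n$. The Chabauty--Shannon--Wyner bound $\tau_n\ge(2/\sqrt3+o(1))^n$, see \cite[Ch.~1]{CS}, has not been improved in the exponent.

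\begin{theorem}\label{thm:kissing}
$\chi(\E^n)\ge(3+o(1))^n/\tau_n$. In particular, if $\tau_n^{1/n}\to2/\sqrt3$, then $\chi(\E^n)^{1/n}\to3\sqrt3/2$.
\end{theorem}

We do not settle Erd\H os's question unconditionally. Our thresholds for $n$ are not explicit, so nothing new follows in small dimensions. No computer assistance is needed. Table~\ref{tbl} lists the bases.

\begin{table}[h]
\begin{tabular}{|c|c|c|}
\hline
bound & base & references\\
\hline
lower & $1.207$ & \cite{FW}\\
lower & $1.239$ & \cite{Rai}\\
lower & $2$ & \cite{Davies}\\
lower & $2.468$ & Theorem~\ref{thm:lower}\\
\hline
upper & $3$ & \cite{LR}\\
upper & $2.598\ldots$ & \cite{Hoffman,Davies2}\\
\hline
\end{tabular}
\medskip
\caption{Exponential bounds on $\chi(\E^n)$}\label{tbl}
\end{table}

Section~\ref{sec:prel} collects the tools. We prove Theorem~\ref{thm:cells} in Section~\ref{sec:reduction} and Theorems~\ref{thm:lower} and~\ref{thm:kissing} in Section~\ref{sec:density}. Section~\ref{sec:questions} contains open questions.

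\section{Preliminaries}\label{sec:prel}

We write $|S|$ for the volume of $S\subset\E^n$, $\ball[c,r]$ for the closed ball with center $c$ and radius $r$, and $\omega_n$ for the volume of the unit ball. The \emph{volume radius} of $S$ is $\vr(S)=(|S|/\omega_n)^{1/n}$. The Brunn--Minkowski and isodiametric inequalities read
\[
\vr(S+T)\ge\vr(S)+\vr(T),\qquad \diam S\ge2\vr(S).
\]
Note also that $\sup_{x\in S}|x|\ge\vr(S)$. Expectation is denoted by $\Ex$, and $Z$ is a standard Gaussian vector in $\E^n$, with density $\gamma$.

We quote two recent results. By \cite[Theorem~1.1]{Davies} and \cite[Theorem~1]{Davies2}, respectively, for $n\ge4$,
\begin{equation}\label{eq:quoted}
\chi(\E^n)\ge\frac1{m_1(\E^n)},\qquad m_1(\E^n)\ge\frac14\Big(\frac2{3\sqrt3}\Big)^n .
\end{equation}

\subsection{Concentrated sets}

Let $\mu$ be Lebesgue measure, or the counting measure of finitely many points (repetitions are allowed). A set $P\subset\ball[c,r]$ with $\mu(P)>0$ is \emph{$\kappa$-concentrated} in this ball if
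\[
\mu(P\cap\ball[c',r'])\le e^{-\kappa n(r^2-r'^2)}\mu(P)\qquad\text{for all $c'$ and all $r'\le r$.}
\]

\begin{lemma}\label{lem:conc}
Let $\kappa>0$ and $0<u\le1$.

(i) If $S$ is bounded, $\mu(S)>0$ and $r_0>0$, then there is a ball $\ball[c,r]$ with $r\le r_0$ in which $P=S\cap\ball[c,r]$ is $\kappa$-concentrated, and such that $\mu(S\cap\ball[y,r_0])\le e^{\kappa nr_0^2}\mu(P)$ for all $y$.

(ii) Let $X$ be uniform in a set that is $\kappa$-concentrated in $\ball[c,r]$, and let $v\in\E^n$. Each of the events $|X-c|^2<r^2-u^2$ and $(X-c)\cdot v>u|v|$ has probability at most $e^{-\kappa nu^2}$.

(iii) Let $X'$ be independent of $X$ and uniform in a set that is $\kappa$-concentrated in $\ball[c',r']$. If $r,r'\le1$ and $|c-c'|\le4$, then
\[
\big||X-X'|^2-(|c-c'|^2+r^2+r'^2)\big|\le20u
\]
with probability at least $1-8e^{-\kappa nu^2}$.
\end{lemma}

\begin{proof}
For (i), maximize $\mu(S\cap\ball[c,r])e^{-\kappa nr^2}$ over $c$ and $r\le r_0$. In (ii), each event is empty or confines $X$ to a ball of radius $\sqrt{r^2-u^2}$, centered at $c$ or at $c+uv/|v|$. For (iii), expand $|(c-c')+(X-c)-(X'-c')|^2$ and apply (ii) to each random term.
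\end{proof}

\subsection{From one distance to an interval}

Spherical means of convolutions are about $n/2$ times differentiable. The next lemma is a quantitative use of this classical fact. Fourier analysis of spherical means is also the starting point of earlier bounds on $m_1(\E^n)$, see \cite{Davies} and the references there.

\begin{lemma}\label{lem:gap}
Let $C>0$ and $\eta=e^{-2C-2}$. Let $A\subset\E^n$ be a compact set with no two points at distance one. Let $X,X'$ be independent random points of $A$ whose densities have squared $L^2$ norms at most $e^{Cn}/\omega_n$. Then
\[
\Pr\big(\big||X-X'|^2-1\big|\le\eta\big)\le2n^2e^{C+1-n}.
\]
\end{lemma}

\begin{proof}
The density of $X-X'$ is $\int e^{iv\cdot\xi}\,d\nu(\xi)$, where the total variation of the measure $\nu$ is at most $e^{Cn}/\omega_n$ by Plancherel's theorem. Put $\alpha=n/2-1$ and $\Omega_\beta(t)=\Gamma(\beta+1)(2/t)^\beta J_\beta(t)$, where $J_\beta$ is the Bessel function. The density of $|X-X'|^2$ is $\frac n2\omega_nF(s)$, where
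\[
F(s)=\int s^\alpha\Omega_\alpha(|\xi|\sqrt s)\,d\nu(\xi).
\]
We have $|\Omega_\beta|\le1$ for $\beta\ge0$, and the power series gives
\[
\frac d{ds}\big(s^\beta\Omega_\beta(|\xi|\sqrt s)\big)=\beta s^{\beta-1}\Omega_{\beta-1}(|\xi|\sqrt s).
\]
So for $k=\lfloor\alpha\rfloor$ and $|s-1|\le\eta$,
\[
|F^{(k)}(s)|\le2\alpha(\alpha-1)\cdots(\alpha-k+1)\,e^{Cn}/\omega_n\le2n\,k!\,e^{Cn}/\omega_n .
\]
Since $A$ is compact, $F$ vanishes in a neighborhood of $1$. By Taylor's formula, $|F(s)|\le2n\eta^ke^{Cn}/\omega_n$ for $|s-1|\le\eta$. The probability is therefore at most $2n^2\eta^{k+1}e^{Cn}$, and $k+1\ge(n-1)/2$.
\end{proof}

\subsection{Close pairs in spherical codes}

We need a counting form of the bound of Kabatiansky and Levenshtein \cite{KL}. Results of this kind are due to Ashikhmin, Barg and Litsyn \cite{ABL}; we include a proof. Fix $a=1/120$ and put
\begin{equation}\label{eq:const}
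t_0=\frac{2\sqrt{a(1+a)}}{1+2a}=\frac{11}{61},\qquad R=(1+a)\ln(1+a)-a\ln a=0.0482637\ldots
\end{equation}
Let $\psi(t)$ be the normalized measure of a cap $\{v:u\cdot v\ge t\}$ of the unit sphere $S^n\subset\E^{n+1}$. For $0\le t\le1/2$ we have $\psi(t)=(1-t^2)^{n/2}e^{o(n)}$.

\begin{lemma}\label{lem:LP}
Fix $\eps>0$. For large $n$ and any $N\ge e^{(R+\eps)n}$ distinct points of $S^n$, there is $t\in[t_0-o(1),1)$ such that at least $n^{-3}N^2\psi(t)$ ordered pairs of distinct points have inner product at least $t$.
\end{lemma}

\begin{proof}
Let $p_j$ be the Gegenbauer polynomials of $S^n$ with $p_j(1)=1$, and let $d_j$ be the dimension of the space of harmonics of degree $j$. Put $k=\lfloor an\rfloor$, so that $D=\sum_{j\le k}d_j=e^{Rn+o(n)}$. The largest zero $z$ of $p_{k+1}$ tends to $t_0$, see \cite{KL}. By Sturm's comparison theorem, the arccosines of consecutive zeros differ by at least $\pi/(k+1+n/2)$, see \cite[\S6.3]{Szego}. So all other zeros are less than $z_*=z-n^{-2}$.

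Let $K(t)=\sum_{j\le k}d_jp_j(z)p_j(t)$. Its coefficients are positive, and $(t-z)K$ is a positive multiple of $p_{k+1}$ by the Christoffel--Darboux formula. Hence $f=(t-z_*)K^2$ is a nonnegative combination of the $p_j$. Its mean is $n^{-2}\|K\|^2$, where the norm is that of $L^2(S^n)$. So the sum of $f(u\cdot v)$ over all pairs of our points is at least $n^{-2}N^2\|K\|^2$. Since $f(1)\le2K(1)^2\le2D\|K\|^2$, pairs of distinct points contribute at least half of this amount.

On the other hand, $f\le0$ on $[-1,z_*]$, and $f$ increases on $[z_*,1]$. If the conclusion failed for every $t\in[z_*,1)$, the contribution of these pairs would be at most
\[
n^{-3}N^2\int_{z_*}^1f'(t)\psi(t)\,dt\le2n^{-3}N^2\|K\|^2,
\]
a contradiction.
\end{proof}

\section{Reduction to systems of cells}\label{sec:reduction}

A \emph{system of cells} with side $L$ is a finite family of compact subsets of $[0,L]^n$ that have equal volumes, diameters at most $1$ and mutual distances greater than $1$. Its \emph{density} is its total volume divided by $L^n$.

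\begin{proposition}\label{prop:cells}
For every $\eps>0$ there is $\eta\in(0,1)$ with the following property. For all large $n$ there is a system of cells with side $L\in[n,n/\eta]$ and density at least $e^{-\eps n}m_1(\E^n)$, whose cells have volume radius greater than $\sqrt3/4$ and mutual distances at least $1+\eta$.
\end{proposition}

We cut a nearly extremal set into pieces and replace each piece by a smoothed copy of almost the same volume. The distances between two smoothed pieces turn out to be all short or all long. Finally we show that ``short'' is a transitive relation.

Throughout this section $0<\eps\le10^{-3}$ is fixed and $n$ is large. We put $\rho_1=e^{-\eps}$ and take $\eta$ from Lemma~\ref{lem:gap} with $C=4-\frac12\ln(1-\rho_1^4)$.

\subsection{Cutting into pieces}

By averaging over translates and inner regularity, there is a compact set $A\subset[0,n]^n$ with no two points at distance one and with $|A|=\delta n^n$, where $\delta\ge m_1(\E^n)/2$.

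Apply Lemma~\ref{lem:conc}(i) with $\kappa=\eps$ and $r_0=1/\sqrt2$ to $A$, remove the resulting set, and repeat as long as at least half of $A$ remains. We obtain disjoint \emph{pieces} $P_i$, each $\eps$-concentrated in a ball $\ball[c_i,r_i]$ with $r_i^2\le1/2$. At each step some ball of radius $r_0$ meets the remaining set in volume at least $\frac12\delta e^{-2}r_0^n\omega_n$. By \eqref{eq:quoted}, this gives $e^{-2n}\omega_n\le|P_i|\le\omega_n$.

By the pigeonhole principle, there are a number $v$ and an index set $I$ with
\[
v\le|P_i|\le2v\quad(i\in I),\qquad v\cdot\#I\ge|A|/(12n).
\]
When the first piece with index in $I$ was chosen, all pieces with index in $I$ were still present. So Lemma~\ref{lem:conc}(i) gives
\begin{equation}\label{eq:ball}
\sum_{i\in I}\big|P_i\cap\ball[y,1/\sqrt2]\big|\le2ve^{\eps n/2}\qquad\text{for all }y.
\end{equation}

Put $D_{ij}=|c_i-c_j|^2+r_i^2+r_j^2$. Lemmas~\ref{lem:conc}(iii) and~\ref{lem:gap} show that
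\begin{equation}\label{eq:Dij}
|D_{ij}-1|\ge\eta/2\qquad\text{for all }i,j\in I .
\end{equation}
We write $i\sim j$ if $D_{ij}<1$. Since $D_{ii}\le1$, we have $i\sim i$.

\begin{lemma}\label{lem:few}
If $J\subset I$ and the average of $D_{ij}$ over $J\times J$ is at most $1-\eta/4$, then $\#J\le e^{\eps n}$.
\end{lemma}

\begin{proof}
Let $\bar c$ be the average of the $c_i$ with $i\in J$. The average of $|c_i-\bar c|^2+r_i^2$ over $J$ is half of that of $D_{ij}$, so it is at most $\frac12-\frac\eta8$. By Markov's inequality, $|c_i-\bar c|^2+r_i^2\le\frac12-\frac\eta{16}$ for at least $\frac\eta8\#J$ indices $i$. For each of them, half of $P_i$ lies in $\ball[\bar c,1/\sqrt2]$ by Lemma~\ref{lem:conc}(ii). Now \eqref{eq:ball} gives $\#J\le32\eta^{-1}e^{\eps n/2}$.
\end{proof}

\subsection{Smoothing the pieces}

By the theorems of Brenier and McCann \cite[Theorems~2.12 and~4.8]{Villani}, there is a convex function $\Phi_i$ whose gradient $T_i$ maps the Gaussian measure to the uniform measure on $P_i$, and whose Alexandrov Hessian satisfies
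\begin{equation}\label{eq:MA}
\det D^2\Phi_i(w)=|P_i|\,\gamma(w)\qquad\text{for almost all }w.
\end{equation}
For $z\in\E^n$ and $0\le\rho<1$, define a random point of $P_i$ by
\[
X_i(z,\rho)=T_i\big(\rho z+\sqrt{1-\rho^2}\,Z\big).
\]
If $|z|^2\le2n$, the density $g$ of $\rho z+\sqrt{1-\rho^2}Z$ with respect to the Gaussian measure satisfies
\begin{equation}\label{eq:chi}
\int g^2\gamma=(1-\rho^4)^{-n/2}e^{\rho^2|z|^2/(1+\rho^2)}\le(1-\rho^4)^{-n/2}e^{2\rho^2n}.
\end{equation}
So for $\rho\le\rho_1$ the density of $X_i(z,\rho)$ has squared $L^2$ norm at most $e^{Cn}/\omega_n$, and Lemma~\ref{lem:gap} applies to it.

Put $\Lambda_i(x)=(1,\,x-c_i,\,|x-c_i|^2)\in\E^{n+2}$, so that $|\Lambda_i|^2\le2$ on $P_i$. For $k\ge1$, expand the tensor-valued function $\Lambda_i(T_i)^{\otimes k}$ as $\sum_{l\ge0}H_{ikl}$, where $H_{ikl}$ is its Hermite component of degree $l$. Then $\Ex\sum_l|H_{ikl}(Z)|^2\le2^k$. Call $z$ \emph{good for $i$} if $\big||z|^2-n\big|\le4\sqrt n$ and, for all $k\ge1$ and $0\le\rho<1$,
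\begin{equation}\label{eq:good}
\sum_l|H_{ikl}(z)|^2\le4^{k+1},\qquad\Ex\,\Lambda_i(X_i(z,\rho))^{\otimes k}=\sum_l\rho^lH_{ikl}(z).
\end{equation}
The second condition is Mehler's formula. For almost every $z$ it holds for all rational $\rho$, and hence for all $\rho$ by continuity. By the inequalities of Markov and Chebyshev, the good points have Gaussian measure at least $1/2$.

\begin{lemma}\label{lem:status}
Let $z$ be good for $i$ and $z'$ be good for $j$. Let $V_\rho=X_i(z,\rho)-X_j(z',\rho)$, with the two terms independent. Then $\Ex|V_{\rho_1}|^2\le1-\eta/2$ if $i\sim j$, and $\Ex|V_{\rho_1}|^2\ge1+\eta/2$ otherwise.
\end{lemma}

\begin{proof}
The claim is obvious if $|c_i-c_j|>4$. Suppose that it fails along a sequence of dimensions, with $|c_i-c_j|\le4$ and hence $|V_\rho|\le6$. We may assume that $i\sim j$ for all members of the sequence or for none. In the first case put $\phi_\rho=|V_\rho|^2$ and $b=1$. In the second put $\phi_\rho=36-|V_\rho|^2$ and $b=35$.

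The variable $\phi_\rho\in[0,36]$ is a bilinear form in $\Lambda_i(X_i(z,\rho))$ and $\Lambda_j(X_j(z',\rho))$, whose norm is bounded by an absolute constant. By independence and \eqref{eq:good}, each moment $\Ex\phi_\rho^k$ extends to an analytic function of $\rho$ in the unit disc. These functions are locally bounded uniformly in $n$. On $|\rho|\le\sqrt{\rho_1}$ they are bounded by $K^k$, for some $K=K(\eps)\ge36$.

Pass to a subsequence along which each moment converges locally uniformly, to a limit $M_k(\rho)$. For each $\rho\in[0,\rho_1]$, the law of $\phi_\rho$ then converges to a law $\mathcal L_\rho$ on $[0,36]$ with moments $M_k(\rho)$. By Lemma~\ref{lem:gap},
\begin{equation}\label{eq:hole}
\mathcal L_\rho\big((b-\eta,b+\eta)\big)=0 .
\end{equation}
It suffices to show that $\mathcal L_{\rho_1}$ is supported in $[0,b-\eta]$.

By \eqref{eq:Dij} and Lemma~\ref{lem:conc}(iii), $\Pr(\phi_0>b)\le8e^{-cn}$ with $c=\eps(\eta/40)^2$. By \eqref{eq:chi} and the Cauchy--Schwarz inequality, $\Pr(\phi_\rho>b)\to0$ for all sufficiently small $\rho$. With \eqref{eq:hole}, this shows that $\mathcal L_\rho$ is supported in $[0,b-\eta]$ for all $\rho$ in some interval $[0,\rho_*]$ with $\rho_*>0$. This property means that $M_k(\rho)\le(b-\eta)^k$ for all $k$, which is a closed condition. So there is a largest such $\rho_*\le\rho_1$.

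Suppose that $\rho_*<\rho_1$. Let $\omega(\rho)$ be the harmonic measure of the slit $[0,\rho_*]$ in the disc $|\rho|<\sqrt{\rho_1}$. The two-constants theorem \cite[\S4.3]{Ransford} gives
\[
|M_k(\rho)|^{1/k}\le(b-\eta)^{\omega(\rho)}K^{1-\omega(\rho)}\qquad\text{for all }k.
\]
Since $\omega(\rho)\to1$ as $\rho\downarrow\rho_*$, the right side is at most $b$ for $\rho$ slightly larger than $\rho_*$. For these $\rho$, the law $\mathcal L_\rho$ is supported in $[0,b]$, and then in $[0,b-\eta]$ by \eqref{eq:hole}. This contradicts the choice of $\rho_*$.
\end{proof}

Now put
\[
\bar T_i(z)=\Ex X_i(z,\rho_1),\qquad\sigma_i^2(z)=\Ex|X_i(z,\rho_1)-\bar T_i(z)|^2\le\tfrac12 .
\]
The expectation in Lemma~\ref{lem:status} equals $|\bar T_i(z)-\bar T_j(z')|^2+\sigma_i^2(z)+\sigma_j^2(z')$.

Apply the pigeonhole principle to the values of $\sigma_i^2$, first for each $i$ and then over $i$. This gives a number $\sigma^2\ge0$ and a set $I'\subset I$ with $\#I'\ge\frac\eta8\#I$, such that each $i\in I'$ has a compact set $E_i$ of good points with Gaussian measure at least $\eta/20$ on which $\sigma^2\le\sigma_i^2\le\sigma^2+\eta/8$. Put $\ell^2=1-2\sigma^2$. By Lemma~\ref{lem:status}, for all $y\in\bar T_i(E_i)$ and $y'\in\bar T_j(E_j)$,
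\begin{equation}\label{eq:dich}
|y-y'|^2\le\ell^2-\eta/2\ \text{ if }i\sim j,\qquad|y-y'|^2\ge\ell^2+\eta/4\ \text{ otherwise.}
\end{equation}
Taking $i=j$ shows that $\eta/2\le\ell^2\le1$.

Next we estimate volumes. The distributional Hessian of $\Phi_i$ dominates the Alexandrov Hessian, so in the order of symmetric matrices
\[
D\bar T_i(z)\ge\rho_1\,\Ex\,D^2\Phi_i\big(\rho_1z+\sqrt{1-\rho_1^2}\,Z\big).
\]
Thus $\bar T_i$ is the gradient of a smooth strictly convex function, and is injective. By \eqref{eq:MA} and the concavity of $\ln\det$, for good $z$,
\[
\det D\bar T_i(z)\ge\rho_1^n|P_i|\,\gamma(z)\,e^{(1-\rho_1^2)(|z|^2-n)/2}\ge e^{-\eps n-2\sqrt n}v\,\gamma(z).
\]
Integrating over $E_i$, we find a compact set $Q_i\subset\bar T_i(E_i)\subset[0,n]^n$ with $|Q_i|=e^{-2\eps n}v$. Let $q$ be the common volume radius of these sets. Then
\begin{equation}\label{eq:total}
\#I'\cdot q^n\omega_n\ge e^{-3\eps n}\delta n^n .
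\end{equation}

\subsection{Transitivity and proof of Theorem~\ref{thm:cells}}

\begin{proof}[Proof of Proposition~\ref{prop:cells}]
We first show that $q>\frac{\sqrt3}4\ell$. Fix $p\in\E^n$, and let $J$ be the set of $i\in I'$ for which $Q_i$ contains a point $y_i\in\ball[p,\ell/\sqrt2]$. Suppose that $J\neq\emptyset$. Applying Lemma~\ref{lem:conc}(i) to the points $y_i$, we obtain $J'\subset J$ with $\#J'\ge e^{-\eps n/2}\#J$ whose points are $\eps$-concentrated in a ball of radius at most $\ell/\sqrt2$.

By Lemma~\ref{lem:conc}(iii), all but an $o(1)$ fraction of the pairs in $J'\times J'$ have $|y_i-y_j|^2<\ell^2+\eta/4$. These pairs satisfy $i\sim j$ by \eqref{eq:dich}, so $D_{ij}\le1-\eta/2$. The other pairs have $D_{ij}\le9$. Lemma~\ref{lem:few} applies to $J'$ and gives $\#J\le e^{2\eps n}$.

So the sets $Q_i+\ball[0,\ell/\sqrt2]\subset[-1,n+1]^n$ cover no point more than $e^{2\eps n}$ times. The Brunn--Minkowski inequality, \eqref{eq:total} and \eqref{eq:quoted} give
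\[
\Big(1+\frac{\ell}{\sqrt2\,q}\Big)^n\le\frac{e^{5\eps n+2}}{\delta}\le8e^{5\eps n+2}\Big(\frac{3\sqrt3}2\Big)^n\le2.62^n .
\]
Since $2.62<1+4/\sqrt6$, we get $q>\frac{\sqrt3}4\ell$. (The older base $3$ would not suffice here.)

Now suppose that $i,j,k\in I'$ satisfy $i\sim j$, $j\sim k$ and $i\not\sim k$. For $x\in Q_i$, $y\in Q_j$ and $x'\in Q_k$, \eqref{eq:dich} gives
\[
\Big|\frac{x+x'}2-y\Big|^2=\frac{|x-y|^2+|x'-y|^2}2-\frac{|x-x'|^2}4\le\frac34\ell^2 .
\]
But $\frac12(Q_i+Q_k)-Q_j$ has volume radius at least $2q>\frac{\sqrt3}2\ell$, a contradiction.

Hence $\sim$ is an equivalence relation on $I'$. By \eqref{eq:Dij} and Lemma~\ref{lem:few}, its classes have at most $e^{\eps n}$ elements. Keep one $Q_i$ from each class and dilate by $1/\ell$. By \eqref{eq:dich} and \eqref{eq:total}, we obtain a system of cells with side $n/\ell\le10n/\eta$, mutual distances at least $1+\eta/10$ and density at least $e^{-4\eps n}\delta\ge e^{-5\eps n}m_1(\E^n)$. It remains to rename $\eps$ and $\eta$.
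\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
We use the standard random covering argument, as in \cite{LR,Davies2}. Repeat the system from Proposition~\ref{prop:cells} with period $L+2$ in each coordinate. The union $U$ of its cells has density at least $p=e^{-\eps n-2}m_1(\E^n)$. Divide the period cube into at most $n^{2n}$ equal half-open cubes of diameter at most $\eta/4$. With positive probability, $k=\lceil(2n\ln n+1)/p\rceil$ independent random translates of $U$ cover the centers of all these cubes.

Color each small cube by a translate that contains its center. Each color class splits into cells of diameter at most $1+\eta/4$ at mutual distances at least $1+3\eta/4$. After rescaling, this is a cell coloring of width $1+\eta/3$. By \eqref{eq:quoted}, $k\le e^{2\eps n}\chi(\E^n)$.
\end{proof}

\section{Density of systems of cells}\label{sec:density}

Thickening the cells and applying the Brunn--Minkowski inequality was used in \cite{KMOR} to bound the density of sets with block structure. We thicken further, so that the cells overlap, and bound the overlaps by means of spherical codes.

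\subsection{Kissing numbers and proof of Theorem~\ref{thm:kissing}}

\begin{proof}[Proof of Theorem~\ref{thm:kissing}]
Take a system of cells with side $L\ge n$ and density $\delta$. Each cell $S$ has $\vr(S)\le1/2$, so $|S+\ball[0,1]|\ge3^n|S|$. If a point $p$ lies in several of the sets $S+\ball[0,1]$, choose in each of the corresponding cells a point of $\ball[p,1]$. These points are more than $1$ apart, so any two of them subtend an angle greater than $\pi/3$ at $p$. There are thus at most $\tau_n$ of them, and $3^n\delta L^n\le\tau_n(L+2)^n$.

Proposition~\ref{prop:cells} now gives $m_1(\E^n)\le e^{o(n)}3^{-n}\tau_n$, and \eqref{eq:quoted} gives the inequality. The last assertion follows from it and the upper bound of \cite{Hoffman,Davies2}.
\end{proof}

\subsection{Local pieces}

Theorem~\ref{thm:lower} follows from Proposition~\ref{prop:cells}, \eqref{eq:quoted} and the next statement.

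\begin{proposition}\label{prop:density}
For large $n$, every system of cells with side $L\ge n$ whose cells have volume radius at least $\sqrt3/4$ has density less than $2.4681^{-n}$.
\end{proposition}

The proof above took a single point from each cell near $p$. We now take a small piece of positive volume. Lemma~\ref{lem:LP} gives a typical piece exponentially many close neighbors, and these neighbors are well separated from each other. We deduce that a piece reaches out towards most of its neighbors, so that two of them come too close. Combining a count of close pairs with a separation property is familiar from bounds on error exponents of codes, see \cite{ABL,BM}.

Suppose that Proposition~\ref{prop:density} fails along a sequence of dimensions. We pass to subsequences freely, and all $o(1)$ terms are uniform over the cells and pieces involved. Let $r$ be the limit of the volume radius of the cells, and put $b=1/8$.

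For a cell $S$ we have $\int|S\cap\ball[y,b]|\,dy=|S|b^n\omega_n$, and the integrand vanishes outside a ball of radius $2$. So at least half of the integral comes from points $y$ at which the integrand is at least $\frac12|S|(b/2)^n$. For each such $y$, apply Lemma~\ref{lem:conc}(i) to $S\cap\ball[y,b]$ with $\kappa=n^{-1/2}$ and $r_0=b$. This gives a \emph{piece} $P(y)$ of volume at least $e^{-\sqrt n}|S\cap\ball[y,b]|$, concentrated in a ball whose center we call $x(y)$.

Sort the points $y$ by the radius of this ball and by $\vr(P(y))$, each to within $1/n$. The pigeonhole principle, applied first within each cell and then to the cells, gives numbers $0<s\le\sigma\le b$ with the following property. At least an $n^{-2}$ fraction of the cells $S$ have a set $Y_S$ of points $y$ such that
\begin{equation}\label{eq:Y}
\vr(\overline{Y_S})\ge\frac{rb}s-o(1),
\end{equation}
and each $P(y)$ with $y\in Y_S$ has volume radius $s+o(1)$ and is concentrated in a ball of radius $\sigma+o(1)$. (We use outer measure in this step, so measurability of $Y_S$ is not needed.) From now on we consider only these cells and pieces. Put
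\[
\theta=\ln\frac\sigma s,\quad w=\sqrt{b^2-\sigma^2},\quad h=\sqrt{1-4s^2},\quad\ell=\sqrt{1-4(\sigma^2-s^2)} .
\]

By Lemma~\ref{lem:conc}(ii), for a piece $P$ with center $x$ and any bounded vector $e$, all but an $o(1)$ fraction of the points $\xi\in P-x$ satisfy
\begin{equation}\label{eq:typ}
|\xi|=\sigma+o(1),\qquad\xi\cdot e=o(1).
\end{equation}
Since $P(y)\subset\ball[y,b]$, this implies $|y-x(y)|\le w+o(1)$.

Take two pieces $P,P'$ with centers $x,x'$ at bounded distance, and discard the points that violate \eqref{eq:typ} for $e=x-x'$. By the Brunn--Minkowski inequality, for either choice of sign there remain $\xi\in P-x$ and $\xi'\in P'-x'$ with $|\xi\pm\xi'|\ge2s-o(1)$.

If $P$ and $P'$ lie in the same cell, the minus sign gives $|x-x'|\le h+o(1)$. So $\diam Y_S\le h+2w+o(1)$, and \eqref{eq:Y} gives
\begin{equation}\label{eq:iso}
rb/s\le h/2+w .
\end{equation}
If they lie in different cells, the plus sign gives $|\xi-\xi'|^2\le4\sigma^2-4s^2+o(1)$, so
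\begin{equation}\label{eq:sep}
|x-x'|\ge\ell-o(1).
\end{equation}

\begin{lemma}\label{lem:list}
Fix $\lambda\in(w,1)$. There are $N$ pieces from different cells with centers in a ball of radius $\lambda+o(1)$, where
\[
N^{1/n}\ge\frac{U(h+2\lambda)}{2.4681}-o(1),\qquad U=\frac b{s(h+2w)} .
\]
Moreover, $U\ge e^{7\theta/8}$.
\end{lemma}

\begin{proof}
The sets $\overline{Y_S}+\ball[0,\lambda-w]$ lie in $[-2,L+2]^n$, and have volume radius at least $rb/s+\lambda-w-o(1)$. The number of these sets is at least $e^{-o(n)}(L/2.4681)^n/(r^n\omega_n)$. So some point $p$ lies in $N$ of them, where
\[
2.4681\,N^{1/n}+o(1)\ge\frac bs\Big(1+\frac{\lambda-w}{rb/s}\Big)\ge\frac bs\cdot\frac{h+2\lambda}{h+2w}
\]
by \eqref{eq:iso}. Each of these $N$ cells has a piece with center within $\lambda+o(1)$ of $p$.

By the Cauchy--Schwarz inequality, $\sigma h+2sw\le b$. Also $2\sigma w\le b^2$. Hence
\[
\sigma(h+2w)=\sigma h+2sw+2\sigma w(1-e^{-\theta})\le b(1+\theta/8),
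\]
and $U\ge e^\theta/(1+\theta/8)\ge e^{7\theta/8}$.
\end{proof}

\begin{lemma}\label{lem:push}
Fix $H,\varrho>0$ and let $M=\lceil e^{Hn}\rceil$. Let $P$ be a piece with center $x$. Let $x_1,\dots,x_M$ be points at mutual distances at least $\ell-o(1)$ in a ball $\ball[x_0,\varrho+o(1)]$, where $|x_0-x|$ is bounded. Put
\[
\alpha=\sigma\Big(\ell\sqrt H-\sqrt{\theta(2\varrho^2-\ell^2)}\Big).
\]
Then for some $j$ the set $\{\xi\in P-x:\xi\cdot(x_j-x)\ge\alpha-o(1)\}$ has volume at least $|P|/(2M)$.
\end{lemma}

\begin{proof}
Split the points into $n$ groups $J_1,\dots,J_n$ of almost equal size, and let
\[
F(\xi)=\frac1n\sum_{l=1}^n\max_{j\in J_l}\xi\cdot(x_j-x_0).
\]
For any choice of $j_l\in J_l$,
\[
\Big|\frac1n\sum_l(x_{j_l}-x_0)\Big|^2=\frac1n\sum_l|x_{j_l}-x_0|^2-\frac1{2n^2}\sum_{l,l'}|x_{j_l}-x_{j_{l'}}|^2 .
\]
So $F$ is Lipschitz with a constant $K$ satisfying $K^2\le\varrho^2-\ell^2/2+o(1)$.

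By the Sudakov--Fernique inequality \cite[Theorem~7.2.11]{Vershynin}, $\Ex\max_{j\in J_l}Z\cdot(x_j-x_0)$ is at least $(\ell-o(1))/\sqrt2$ times the expected maximum of $\#J_l$ independent standard normal variables. That expected maximum is $(1+o(1))\sqrt{2Hn}$. So the mean of $F$ on the unit sphere is at least $\ell\sqrt H-o(1)$. By concentration on the sphere \cite{Ledoux}, $F$ falls below its mean by $Ku$ on a set of normalized measure at most $e^{-(n-1)u^2/2}$.

A subset of $P-x$ of volume at least $|P|/4$ lies in $\ball[0,\sigma+o(1)]$, so the directions of its points have outer measure at least $e^{-(\theta+o(1))n}$. Therefore
\[
F(\xi/|\xi|)\ge\ell\sqrt H-K\sqrt{2\theta}-o(1)
\]
on at least three quarters of $P-x$. With \eqref{eq:typ} for $e=x_0-x$, we get $\max_j\xi\cdot(x_j-x)\ge\alpha-o(1)$ on at least half of $P-x$. Some $j$ attains the maximum on at least a $1/M$ fraction of this half.
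\end{proof}

\subsection{Proof of Proposition~\ref{prop:density}}

We will choose $d\in[0.9,1.1]$ and define $\lambda$ by $2\lambda^2(1-t_0)=d^2$, that is, $2\lambda=\sqrt{2.44}\,d$. Our choice will satisfy
\begin{equation}\label{eq:W}
U\big(h+\sqrt{2.44}\,d\big)\ge2.5903 .
\end{equation}
Since $2.5903/2.4681>1.0495$ and $e^R<1.04945$, Lemma~\ref{lem:list} then gives $N\ge e^{(R+\eps_0)n}$ with a fixed $\eps_0>0$.

Lift the $N$ centers to a hemisphere of radius $\lambda+o(1)$ in $\E^{n+1}$ lying over their ball, and apply Lemma~\ref{lem:LP}. Call the pairs it provides \emph{neighbors}, and let $t\ge t_0$ be the limit of the threshold. Neighboring centers have squared distance at most $2\lambda^2(1-t)+o(1)$. So by \eqref{eq:sep},
\begin{equation}\label{eq:t}
d^2\,\frac{1-t}{1-t_0}\ge\ell^2 .
\end{equation}
We also note that $h\ge\sqrt{15}/4$ and
\begin{equation}\label{eq:ell}
\ell^2\ge\tfrac{15}{16}+\tfrac1{16}e^{-2\theta}\ge e^{-\theta/8}\ge1-\theta/8 .
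\end{equation}

\medskip
\noindent\textbf{Case 1: $\sigma\le0.1$ or $\theta\ge0.03$.} If $\sigma\le0.1$, then $s(h+2w)\le\sigma+b^2$, so $U\ge1/0.925$ and $U(h+\sqrt{2.44}\,\ell)>2.65$. If $\theta\ge0.03$, then by Lemma~\ref{lem:list} and \eqref{eq:ell},
\[
U(h+\sqrt{2.44}\,\ell)\ge2.5302\,e^{13\theta/16}>2.592 .
\]
In both situations \eqref{eq:W} holds with some $d<\ell$, which contradicts \eqref{eq:t}.

\medskip
\noindent\textbf{Case 2: $0.1<\sigma\le1/8$ and $\theta<0.03$.} Put
\[
u=\sqrt\theta,\qquad\beta=0.68-2.12u-1.1u^2\in[0.27,0.68],\qquad d^2=1+\sigma\beta\le1.085 .
\]

We first check \eqref{eq:W}. By concavity, $\sqrt{2.44(1+y)}\ge1.562+0.765y$ for $0\le y\le0.085$. Hence $h+\sqrt{2.44}\,d\ge B(\sigma)$, where
\[
B(\sigma)=\sqrt{1-4\sigma^2}+1.562+0.765\,\sigma\beta .
\]
This function is concave, so it is enough to consider $\sigma=0.1$ and $\sigma=1/8$. At both points $B\ge2.55$. Since $U\ge1+\frac78u^2$, it follows that $UB\ge B+2.23u^2$. Therefore
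\begin{align*}
UB(0.1)&\ge2.5938-0.163u+2.12u^2>2.5906,\\
UB(1/8)&\ge2.5952-0.203u+2.12u^2>2.5903,
\end{align*}
which proves \eqref{eq:W}.

By \eqref{eq:t} and \eqref{eq:ell}, $1-t\ge\frac{50}{61}\cdot\frac{0.996}{1.085}>\frac34$. So $t\in[t_0,1/4]$. On this interval put
\[
H(t)=R+\tfrac12\ln(1-t^2)\ge\tfrac1{64},\qquad H_0=H(t_0)=0.031734\ldots
\]
Write $H=H(t)$ and $M=\lceil e^{Hn}\rceil$. For large $n$ there are at least $n^{-3}N^2(1-t^2)^{n/2}e^{-o(n)}\ge3NM$ ordered pairs of neighbors. The neighbors of a given center are projections of points of a spherical cap, so they lie in a ball of radius $\varrho+o(1)$, where $\varrho=\lambda\sqrt{1-t^2}$.

Let $P_i$ and $x_i$ denote our $N$ pieces and their centers. For neighbors $i,j$ let
\[
C_{ij}=\{\xi\in P_i-x_i:\xi\cdot(x_j-x_i)\ge\alpha-o(1)\},
\]
with $\alpha$ and the error term as in Lemma~\ref{lem:push}. By that lemma and \eqref{eq:sep}, each $i$ has fewer than $M$ neighbors $j$ with $|C_{ij}|<|P_i|/(2M)$. So for some pair of neighbors, both $C_{ij}$ and $C_{ji}$ have volume radius at least $se^{-H}-o(1)$.

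By the Brunn--Minkowski inequality, there are $\xi\in C_{ij}$ and $\xi'\in C_{ji}$ with $|\xi+\xi'|\ge2se^{-H}-o(1)$. Then
\[
|\xi-\xi'|^2\le4\sigma^2\big(1-e^{-2\theta-2H}\big)+o(1)\le\sigma(\theta+H_0)+o(1).
\]
The points $x_i+\xi$ and $x_j+\xi'$ lie in different cells, so they are more than $1$ apart. Expanding their squared distance and passing to the limit, we obtain
\begin{equation}\label{eq:final}
1\le d^2\frac{1-t}{1-t_0}-4\sigma\ell\sqrt{H(t)}+4\sigma u\sqrt{2\varrho^2-\ell^2}+\sigma(u^2+H_0).
\end{equation}

It remains to estimate the right side. The derivative in $t$ of the sum of its first two terms is at most
\[
-1.22+\frac{2\sigma t}{(1-t^2)\sqrt{H(t)}}\le-1.22+\frac8{15}<0 .
\]
So this sum is at most $d^2-4\sigma\ell\sqrt{H_0}$. Next, $d^2\le1.085-0.265u$ and \eqref{eq:ell} give
\[
2\varrho^2-\ell^2\le(1+t_0)d^2-1+u^2/8\le0.53^2 .
\]
Finally, $\ell\ge1-u^2/8$, $4\sqrt{H_0}<0.72$ and $4\sqrt{H_0}-H_0>0.6808$. So the right side of \eqref{eq:final} is at most
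\[
d^2-\sigma(0.6808-2.12u-1.09u^2)<d^2-\sigma\beta=1 .
\]
This contradiction proves Proposition~\ref{prop:density}, and with it Theorem~\ref{thm:lower}.\qed

\section{Open questions}\label{sec:questions}

\begin{openquestion}
Is $\lim_{n\to\infty}\chi(\E^n)^{1/n}=3\sqrt3/2$?
\end{openquestion}

By Theorem~\ref{thm:kissing}, a negative answer would give an exponential improvement of the lower bound on kissing numbers in infinitely many dimensions. Sharper versions of Lemmas~\ref{lem:LP} and~\ref{lem:push} would raise the constant $2.468$.

\begin{openquestion}
Does Theorem~\ref{thm:cells} remain true if the cells are required to be convex? Do the sublattice colorings of \cite{Coulson,ABPR} need only $e^{o(n)}\chi(\E^n)$ colors?
\end{openquestion}

\begin{openquestion}
Is $\inf_{\eta>0}\chi_c(\E^n,\eta)/\chi(\E^n)$ bounded by a polynomial in $n$, or even by a constant?
\end{openquestion}

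An effective version of Lemma~\ref{lem:status} would be a first step. It might also lead to new bounds in specific dimensions.

\end{document}
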